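\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\af}{\mathbb{A}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\wt}{\widetilde}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Small points on subvarieties]{The dynamical Manin--Mumford and Bogomolov problems for shift-like and monic H\'enon automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

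\begin{abstract}
We prove that every infinite set of periodic points of a shift-like polynomial automorphism of $\af^k$ of coprime type is Zariski dense, for all $k\geq 3$. Over a number field, the number of points of small canonical height on a hypersurface is bounded in terms of the map and the degree of the hypersurface. Hence every sequence of distinct periodic points is equidistributed at every place. For a class of H\'enon maps of $\af^{2s}$ containing the general monic map, we show that either there is a proper periodic subvariety of positive dimension, or all exceptional subvarieties come from reversing involutions.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial automorphism $f$ of $\af^k$ of degree at least two is \emph{regular} if the indeterminacy loci of $f$ and $f^{-1}$ in $\pp^k$ are disjoint. Suppose that $f$ is defined over a number field $K$. Lee \cite{Le} constructed a measure $\mu_{f,v}$ at each place $v$ and proved that the Galois orbits of a sequence of periodic points converge to it, provided that the sequence is \emph{generic}, meaning that no proper subvariety contains infinitely many of its terms. To decide which sequences are generic is the dynamical Manin--Mumford problem for $f$. The same question for points whose canonical height $\hh$ tends to zero is the dynamical Bogomolov problem.

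We solve both problems for the standard analogues of H\'enon maps in higher dimension. Let $s,u\geq1$ and $k=s+u$. A \emph{shift-like map of type $(s,u)$} is
\[
\varphi(z_{-u},\dots,z_{s-1})=(z_{-u+1},\dots,z_s),\qquad
z_s=p(z_0)+az_{-u}+\sum_{-u<j<s,\ j\neq0}c_jz_j,
\]
where $p$ is a polynomial of degree $d\geq2$ and $a\neq0$. The case $c_j=0$ was introduced by Bedford and Pambuccian \cite{BP}. The iterate $f=\varphi^{su}$ is regular.

\begin{thmA}
Let $\varphi$ be a shift-like map of type $(s,u)$ over a field $K$ of characteristic zero, with $\gcd(s,u)=1$ and $k\geq3$.
\begin{enumerate}
\item Every infinite set of periodic points in $\af^k(\overline K)$ is Zariski dense.
\item Let $K$ be a number field. For every $D$ there are $\epsilon>0$ and $C$ such that every hypersurface of degree at most $D$ over $\overline K$ contains at most $C$ points with $\hh<\epsilon$.
\item Let $K$ be a number field. The Galois orbits of any sequence of distinct periodic points are equidistributed with respect to $\mu_{f,v}$, for every place $v$.
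\end{enumerate}
\end{thmA}

There is no further condition on $p$, $a$ or the $c_j$. Both conditions on the type are needed. If $\gcd(s,u)>1$ and $c_j=0$, an iterate of $\varphi$ is a product. If $k=2$, the fixed curve of a reversing involution contains infinitely many periodic points \cite{DF}.

Our second result concerns maps for which reversibility does occur. A \emph{monic H\'enon map} of $\af^s\times\af^s$ is
\[
f(x',x)=(x,P(x)-Bx'),\qquad P_i(x)=x_i^d+p_i(x),\quad \deg p_i<d,
\]
where $d\geq2$ and $B$ is an invertible diagonal matrix. It is regular. We call it \emph{well coupled} if
\begin{itemize}
\item the exponent of each monomial of $p_i$ lies in the convex hull of the exponents of $1$, $x_i^{d-1}$ and the pure powers $x_j^e$ occurring in $p_i$;
\item there is no nonempty proper set $J$ of indices such that the $P_i$ with $i\in J$ involve only the $x_j$ with $j\in J$.
\end{itemize}
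Both conditions hold if $x_j^{d-1}$ occurs in $p_i$ for all $i\neq j$, hence on a dense Zariski open set of monic maps. The first holds for every linearly coupled lattice of plane H\'enon maps of degree $d$. We say that a subvariety \emph{has dense small points} if its points with $\hh<\epsilon$ are Zariski dense in it for every $\epsilon>0$.

\begin{thmB}
Let $f$ be a well coupled monic H\'enon map over $\overline\qq$ and let $V\subsetneq\af^{2s}$ be irreducible of positive dimension.
\begin{enumerate}
\item If $V$ has dense small points, then $\{(x,x):x\in V\}$ lies in a proper subvariety of $\af^{2s}\times\af^{2s}$ which is periodic under $f\times f^{-1}$.
\item Suppose that $f$ has no proper periodic subvariety of positive dimension. Then $V$ has dense small points if and only if it is an $s$-dimensional component of $\Fix(\iota)$ for a polynomial involution $\iota$ with $\iota f^q\iota=f^{-q}$ for some $q\geq1$.
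\end{enumerate}
\end{thmB}

Both theorems come from a result on recurrences $y_{i,n+1}=y_{i,n}^d+\cdots$ indexed by a finite set $I$. The terms in it are defined in Sections~3 and~4. A solution is a subvariety of the state space, smallness expresses canonical height zero, a branch is a suitable valuation at infinity, and a degenerate solution is one whose orbit is not Zariski dense.

\begin{thmC}
Let $A$ be a small solution of a monic system indexed by $I$. If $A$ has a branch and $\dim A<|I|$, then $A$ is degenerate.
\end{thmC}

We prove Theorem~C by induction, degenerating $A$ at infinity to solutions of a triangular system with more homogeneity. These are again small (Section~4), so they satisfy an equation. The difficulty is to return from that equation to $A$, since the boundary may lie in a neutral or superattracting cycle. A dimension count shows that a dense orbit cannot approach a hypersurface at infinity at the full rate $d^n$ (Section~5). Any slower approach contradicts the product formula (Section~6).

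In the plane the problem was posed by Dujardin and Favre \cite{DF}, and their conjecture was recently proved by Gauthier and Zhang \cite{GZ}. The case $s=1$ of Theorem~B is contained in \cite{GZ}. We take from that paper the passage to $f\times f^{-1}$ and the way of recovering an involution. Its main step compares two B\"ottcher coordinates on a curve and applies Xie's algebraicity criterion \cite{X2}; our Section~5 is a substitute for that criterion. For endomorphisms, known cases include split maps \cite{GNY}, lifts of Frobenius \cite{X1}, and curves avoiding superattracting orbits at infinity under regular polynomial maps of the plane \cite{DFR}, where the dynamics at infinity is also the main tool. Gauthier and Taflin \cite{GT} have uniform results for general endomorphisms and subvarieties of bounded degree.

We do not solve the problem for all regular automorphisms, as the monic form of the leading terms is essential here. Nor do we determine which maps satisfy the hypothesis of Theorem~B(2). The constants in Theorem~A are not effective.

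\section{Preliminaries}

\subsection{Notations}
Except in the proof of Theorem~A(1), $K$ is a number field containing $\sqrt{-1}$. For a place $v$, the absolute value $|\cdot|_v$ extends the usual one on $\qq$, and $n_v=[K_v:\qq_v]/[K:\qq]$. A \emph{degree function} on a $K$-domain is the negative $\nu$ of a real valuation which is trivial on $K$; thus $\nu(0)=-\infty$. It is \emph{divisorial} if it is a positive multiple of the pole order along a prime divisor of a normal model of the fraction field.

\subsection{Regular automorphisms}
Let $f$ be regular and $d_\pm=\deg f^{\pm1}$. By \cite{Si,K,Le}, the limits $G_v^\pm=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|_v$ exist, and $G_v=\max(G_v^+,G_v^-)$ satisfies
\begin{equation}\tag{A}\label{green}
\bigl|G_v(x)-\log^+\|x\|_v\bigr|\leq c_v,\qquad c_v=0\text{ for almost all }v.
\end{equation}
At archimedean places the $G_v^\pm$ are continuous and plurisubharmonic. Summing over places gives heights $\hh^\pm$, and $\hh=\hh^++\hh^-$ vanishes at periodic points. The periodic points are Zariski dense \cite[Theorem~C]{Le}, \cite{DS}.

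Write $\Lambda$ for the largest dynamical degree of a birational map. If the indeterminacy locus of $f^{-1}$ has dimension $s-1$, then $\Lambda(f)=d_+^s$ \cite{Si}. One has $\Lambda(f^n)=\Lambda(f)^{|n|}$. Moreover $\Lambda$ is multiplicative on products and invariant under generically finite semiconjugacies \cite{DN}.

\subsection{Small sections}
We use the step on which Yuan's equidistribution theorem rests.

\begin{thm}[Yuan]\label{yuan}
Let $g$ be an endomorphism of a projective variety $X/K$ polarized by $L$, and give $L$ its canonical metrics. Let $v_0$ be a complex place, $\mu$ the canonical probability measure on $X(\cc)$, and $\psi$ a continuous function with $\int\psi\,d\mu<0$. Then there are $M,N\geq1$ and a nonzero $a\in H^0(X,L^{\otimes N})$ such that $\|a\|_v\leq1$ everywhere for $v\neq v_0$, and $\|a\|_{v_0}e^{M\psi}<1$ everywhere.
\end{thm}
\begin{proof}
We may increase $\psi$ to a smooth function. Multiply the metric at $v_0$ by $e^{\epsilon\psi}$, with $\epsilon>0$ rational. By \cite[Lemma~3.3]{Y}, the resulting $\chi$-volume is at least $-c\epsilon\int\psi\,d\mu+O(\epsilon^2)$ with $c>0$. This is positive for small $\epsilon$, and Minkowski's theorem gives $a$, with $M=N\epsilon$.
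\end{proof}

\section{Monic systems and their faces}

Fix $d\geq2$, a finite set $I$ and integers $m_i\geq0$. Consider variables $y_{i,n}$ for $i\in I$ and $n\geq-m_i$, with the shift $\sigma y_{i,n}=y_{i,n+1}$. The variables with first index $i$ form the \emph{chain} $i$. A \emph{weight} $\theta\in\mathbb R^I$ gives $y_{i,n}$ the degree $d^n\theta_i$, and $\theta(Q)$ denotes the weighted degree of a polynomial $Q$.

\begin{df}
A \emph{monic system} is a system of equations
\[
y_{i,n+1}=y_{i,n}^d+\sigma^nQ_i\qquad(i\in I,\ n\geq0),
\]
where the $Q_i$ are polynomials over $K$ such that
\begin{itemize}
\item[(S1)] each variable has degree less than $d$ in $Q_i$, and some positive weight $\kappa$ satisfies $\kappa(Q_i)<d\kappa_i$ for all $i$;
\item[(S2)] the exponent of each monomial of $Q_i$ lies in the convex hull of those of $1$, $y_{i,0}^{d-1}$ and the pure powers $y_{j,l}^e$ occurring in $Q_i$.
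\end{itemize}
\end{df}

The quotient by these equations is the \emph{state ring} $R$. By (S1) it is the polynomial ring in the $y_{i,n}$ with $n\leq0$, and $\sigma$ acts on it. A \emph{solution} is a quotient domain $A$ of $R$. It is \emph{degenerate} if there is a nonzero $P\in R$ with $\sigma^nP=0$ in $A$ for all large $n$.

A weight $\theta\geq0$ is \emph{admissible} if $\theta(Q_i)\leq d\theta_i$ for all $i$. By (S2), this means that
\begin{equation}\tag{B}\label{adm}
e\,d^l\theta_j\leq d\theta_i\quad\text{whenever }y_{j,l}^e\text{ occurs in }Q_i.
\end{equation}
The weighted degree on the polynomial ring $R$ then satisfies $\theta(\sigma P)\leq d\theta(P)$.

Let $\theta$ be positive and admissible, and let $Q_i^\theta$ be the part of $Q_i$ of degree $d\theta_i$. Call $i$ \emph{free} if $Q_i^\theta=0$. Number the indices so that $\theta_i/\kappa_i$ is nonincreasing. By (S2), each monomial of $Q_i^\theta$ lies in the convex hull of the pure powers giving equality in \eqref{adm}. For these, (S1) gives $\theta_j/\kappa_j>\theta_i/\kappa_i$. Hence $Q_i^\theta$ involves only chains $j<i$.

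Choose $n_i\geq0$ such that $n_i+l\geq n_j$ whenever $y_{j,l}$ occurs in $Q_i^\theta$, taking all $n_i=0$ when possible. Let $w_i$ be the class of $y_{i,n_i}$ in degree $d^{n_i}\theta_i$ of the graded polynomial ring $\gr R$. The \emph{face ring} is $S=K[w_i:i\in I]\subset\gr R$. We also write $\sigma$ for the induced endomorphism of $\gr R$, and $a\mapsto\wt a$ for the homomorphism $S\to R$ with $\wt w_i=y_{i,n_i}$.

\begin{lem}\label{face}
\begin{enumerate}
\item $S$ is a polynomial ring in the $w_i$, and $\gr R$ is free over $S$.
\item $\sigma w_i=w_i^d+q_i(w_1,\dots,w_{i-1})$, and $q_i=0$ if and only if $i$ is free.
\item $S$ is finite and free over $\sigma S$. The finite products $\prod(\sigma^nw_i)^{e_{i,n}}$ with $0\leq e_{i,n}<d$ form a basis of $S$.
\item $S$ is the state ring of a monic system with variables $\sigma^nw_i$, $n\geq0$, called the \emph{face system}.
\end{enumerate}
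\end{lem}
\begin{proof}
The classes of the $y_{i,n}$ satisfy the equations with $Q_i^\theta$ in place of $Q_i$. So $w_i$ is a monic polynomial in $y_{i,0}$ with coefficients in the earlier chains. Thus $\gr R$ is finite and free over the polynomial ring in the $w_i$ and the $y_{j,l}$ with $l<0$. This gives (1), and the choice of the $n_i$ gives the formula in (2). The monomials $\prod w_i^{e_i}$ with $e_i<d$ are then a basis of $S$ over $\sigma S$, and (3) follows by iteration. By (3) and (S1), $q_i=\sigma^{n_i}Q_i^\theta$ vanishes only if $Q_i^\theta$ does. Finally, the $Q_i^\theta$ inherit (S1) and (S2).
\end{proof}

\begin{lem}\label{weights}
Let $\nu$ be a rational-valued degree function on a solution. Put $\ell_i=\max\bigl(0,\limsup d^{-n}\nu(y_{i,n})\bigr)$. There is a least admissible weight $\theta\geq\ell$. If $\theta$ is positive, then it is rational and, for all large $n$,
\begin{equation}\tag{C}\label{dom}
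\nu(y_{i,n})\leq d^n\theta_i\qquad(i\in I),
\end{equation}
with equality for free $i$.
\end{lem}
\begin{proof}
By induction through the equations, $\nu(y_{i,n})\leq Cd^n\kappa_i$. So admissible weights above $\ell$ exist, and their infimum satisfies \eqref{adm}. Suppose that $\theta>0$ and that \eqref{dom} holds for the chains $j<i$. Then $\nu(\sigma^nQ_i)\leq d^{n+1}\theta_i$ for large $n$: use the induction hypothesis for $Q_i^\theta$, and $\ell\leq\theta$ for the other terms. If $\nu(y_{i,n})>d^n\theta_i$ for one large $n$, then $d^{-n}\nu(y_{i,n})$ is constant from then on, contrary to $\ell_i\leq\theta_i$.

If $i$ is free, minimality gives $\theta_i=\ell_i$. Also $\nu(\sigma^nQ_i)\leq d^{n+1}\theta'$ for some $\theta'<\theta_i$ and all large $n$. So $d^{-n}\nu(y_{i,n})$ exceeds $\theta'$ at some large $n$ and is constant afterwards, equal to $\ell_i$. If $i$ is not free, $\theta_i$ is a rational multiple of an earlier $\theta_j$.
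\end{proof}

\begin{df}
A \emph{branch} of a solution $A$ is a degree function $\nu$ on $A$ together with a positive rational admissible weight $\theta$, such that
\begin{itemize}
\item[(B1)] \eqref{dom} holds for all large $n$, with equality for free $i$;
\item[(B2)] $\nu$ is bounded below on $A$ by a divisorial degree function;
\item[(B3)] there is $n_0$ such that every degree function satisfying \eqref{dom} for all large $n$ satisfies it for all $n\geq n_0$; and every degree function which is $\leq0$ on the $y_{i,n}$ for all large $n$ is $\leq0$ on $A$.
\end{itemize}
\end{df}

We may multiply $(\nu,\theta)$ by a positive integer, so we assume that all variables have integer degree.

\section{Small solutions and their degenerations}

A \emph{seminorm} at $v$ on a $K$-algebra is required to be submultiplicative, to be ultrametric if $v$ is finite, and to satisfy $\|cx\|_v=|c|_v\|x\|_v$ and $\|1\|_v\leq1$.

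\begin{df}
A solution $A$ is \emph{small} if it has a seminorm at each place such that
\begin{itemize}
\item $\|y_{i,n}\|_v\leq C_v$ for all $i,n$, where $C_v=1$ for almost all $v$;
\item $\prod_v\|x\|_v^{n_v}\geq1$ for every nonzero $x\in A$.
\end{itemize}
\end{df}

The product makes sense because almost all its factors are at most $1$.

\begin{lem}\label{mink}
Let $A$ be small and let $E\subset A$ be a subspace of dimension $D$. For each $v$ choose a $K$-basis of $E$ whose elements have $\|\cdot\|_v\leq1$, the same basis for almost all $v$. Let $\delta_v$ be its determinant with respect to a fixed basis. Then $\prod_v|\delta_v|_v^{n_v}\leq(C_KD)^D$.
\end{lem}
\begin{proof}
Otherwise the adelic Minkowski theorem \cite[Appendix~C]{BG} gives a nonzero $x\in E$ whose coordinates in the $v$-th basis have absolute value at most $1$ for finite $v$ and at most $1/(2D)$ for infinite $v$. Then $\prod\|x\|_v^{n_v}<1$.
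\end{proof}

\begin{lem}\label{north}
Let $A$ be small and let $E\subset R$ be finite-dimensional. If $\sigma^n:E\to A$ has a nonzero kernel for every $n$, then $A$ is degenerate.
\end{lem}
\begin{proof}
Fix a basis $P_1,\dots,P_m$ of $E$. There are $\lambda_v\in K^*$, almost all equal to $1$, with $\|\lambda_v\sigma^nP_j\|_v\leq1$ for all $j,n$. For each $v$, choose among the $\lambda_v\sigma^nP_j$ a basis of the image whose determinant is $v$-adically largest. Lemma~\ref{mink} then bounds the height of the Pl\"ucker vector of the kernel independently of $n$. By Northcott's theorem only finitely many kernels occur. Multiply together one nonzero element from each.
\end{proof}

From now until Proposition~\ref{return}, $A$ is a solution of dimension $r$ with a branch $(\nu,\theta)$, and $S$ is the face ring.

\begin{lem}\label{rees}
After rescaling the branch, there are finitely many integer-valued degree functions $\nu_j$ on $A$ and an integer $n_*$ such that $\deg=\max_j\nu_j$ has the following properties for $n\geq n_*$.
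\begin{enumerate}
\item $\deg\sigma^nP\leq d^n\theta(P)$ for $P\in R$. So $\sigma^n$ induces $\pi_n:S\to\gr A$, with $\pi_{n+1}=\pi_n\sigma$.
\item $\gr A$ is reduced, of pure dimension $r$, and finite over $\pi_n(S)$.
\item There is an integer $M_0$ with $-M_0\deg x\leq\nu(x)\leq\deg x$ for all nonzero $x\in A$.
\end{enumerate}
\end{lem}
\begin{proof}
The algebra $\mathcal R_N=K[t,\ y_{i,n}t^{d^n\theta_i}:n\geq N]\subset A[t]$ is finitely generated, by admissibility. By (B3) and the valuative criterion, its integral closure $\mathcal R$ in $A[t]$ does not depend on $N\geq n_0$, and $\mathcal R[1/t]=A[t^{\pm1}]$. In particular $\mathcal R$ is finite over each $\mathcal R_N$.

Let $\deg x$ be the least $l$ with $xt^l\in\mathcal R$. Then $\deg=\lceil\max\nu_j\rceil$, where $\nu_j=-\operatorname{ord}_{E_j}/\operatorname{ord}_{E_j}(t)$ and the $E_j$ are the components of $t=0$ in the normalization of $\mathcal R$. These are the Rees valuations \cite[Chapter~10]{SH}. Rescaling $\theta$ makes them integer-valued, and then $\gr A=\mathcal R/t\mathcal R$ is reduced. It has pure dimension $r$ by Krull's theorem. It is finite over $\pi_n(S)$, which contains the image of $\mathcal R_N$ for large $N$. Statement (1) holds with $n_*=n_0+\max m_i$.

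Integral dependence gives $\nu\leq\deg$. Take a normal projective model carrying the divisor in (B2). As $\mathcal R$ is finitely generated, there is an effective divisor $D$ with $\operatorname{div}(x)+\deg(x)D\geq0$ for all $x\neq0$. Intersecting with a power of an ample class bounds the order of vanishing of $x$ along any fixed prime divisor by a multiple of $\deg x$.
\end{proof}

Suppose that $A$ is small. For homogeneous $\xi\in\gr A$, let $\|\xi\|_v$ be the infimum of the seminorms of its representatives. The next argument is of Fekete type; compare \cite{RLV}.

\begin{prop}\label{fekete}
Every nonzero homogeneous $\xi\in\gr A$ satisfies $\prod_v\|\xi\|_v^{n_v}\geq1$.
\end{prop}
\begin{proof}
Suppose not. After replacing $\xi$ by a power, there are representatives $x_v$ and scalars $\lambda_v\in K^*$ with
\[
\|\lambda_vx_v\|_v\leq1,\qquad \prod_v|\lambda_v|_v^{n_v}=e^\eta>1,
\]
where $\lambda_v=1$ and $x_v$ is a fixed element for almost all $v$.

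By Lemmas~\ref{face}(3) and~\ref{rees}(2), $(\gr A)_{\leq N}$ is spanned by leading forms of products $z$ of $O(\log N)$ factors, each of which is a $y_{i,n}$ or belongs to a fixed finite set. Such a $z$ has $\|z\|_v\leq N^{O(1)}$ at a fixed finite set of places and $\|z\|_v\leq1$ at the others.

Put $m=\lfloor N/(2\deg\xi+2)\rfloor$. Since $\xi$ is nonzero on an $r$-dimensional component of $\gr A$, the space $\xi^m(\gr A)_{\leq N/2}$ has dimension at least $cN^r$ with $c>0$. So we can choose a basis of $(\gr A)_{\leq N}$ consisting of at least $cN^r$ elements $\xi^m\overline z$ and of other elements $\overline z$. It has $O(N^r)$ elements. At $v$, lift it to the basis of $A_{\leq N}$ formed by the $x_v^mz$ and the $z$. The transition matrices between these bases are unipotent. After rescaling the basis vectors to have seminorm at most $1$, we get
\[
\sum_v n_v\log|\delta_v|_v\geq\eta\,m\,cN^r-O(N^r\log N).
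\]
For large $N$ this contradicts Lemma~\ref{mink}.
\end{proof}

For each minimal prime $\mathfrak q$ of $\gr A$, let $A_{\mathfrak q}$ be the image of $\pi_{n_*}:S\to\gr A/\mathfrak q$.

\begin{cor}\label{inherit}
If $A$ is small, each $A_{\mathfrak q}$ is a small solution of the face system, of dimension $r$.
\end{cor}
\begin{proof}
The dimension comes from Lemma~\ref{rees}(2). On homogeneous elements use the quotient seminorms of $\gr A/\mathfrak q$. On other elements take the sum over homogeneous components, or the maximum if $v$ is finite. Choose a homogeneous $\zeta\notin\mathfrak q$ with $\zeta\mathfrak q=0$. For homogeneous $\xi\notin\mathfrak q$ we have $\|\zeta\xi^m\|_v\leq\|\zeta\|_v\|\xi\bmod\mathfrak q\|_v^m$. Apply Proposition~\ref{fekete} to $\zeta\xi^m$ and let $m\to\infty$.
\end{proof}

\section{Contact at infinity}

This section is purely geometric. For a homogeneous $a\in S$ and $n\geq n_*$, define the \emph{contact}
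\[
\Delta_n(a)=d^n\deg a-\nu(\sigma^n\wt a)\in[0,\infty].
\]
It is additive on products, and $\Delta_n(a+b)\geq\min(\Delta_n(a),\Delta_n(b))$ for forms of the same degree. It vanishes on the free $w_i$ for large $n$. Since $\sigma^j\wt a$ and $\wt{\sigma^ja}$ have the same leading form,
\begin{equation}\tag{D}\label{shift}
\min\bigl(\Delta_n(\sigma^ja),d^n\bigr)=\min\bigl(\Delta_{n+j}(a),d^n\bigr).
\end{equation}

\begin{prop}\label{contact}
If $A$ is not degenerate, then $\liminf d^{-n}\Delta_n(a)=0$ for every nonzero homogeneous $a\in S$.
\end{prop}
\begin{proof}
Call a set of integers \emph{large} if, for some nonzero $P\in R$, it contains all but finitely many $n$ with $\sigma^nP\neq0$ in $A$. As $A$ is a nondegenerate domain, large sets are infinite and stable under finite intersections and under $n\mapsto n-1$. Let $\mathfrak p$ be the span of the forms $a$ for which there is $\epsilon>0$ with $\Delta_n(a)\geq\epsilon d^n$ on a large set. It is a proper radical ideal, it is saturated with respect to the free $w_i$, and $\sigma\mathfrak p\subset\mathfrak p$ by \eqref{shift}. It suffices to show that $\mathfrak p=0$. Suppose otherwise.

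\smallskip\noindent\emph{Step 1: an invariant divisor of small multiplicity.}
Let $S_i=K[w_1,\dots,w_i]$, and take the least $i$ with $\mathfrak p\cap S_i\neq0$. This intersection generates a proper radical ideal of $\Frac(S_{i-1})[w_i]$. Let $\alpha\in S_i$ be a primitive generator. It is homogeneous and squarefree, it divides $\sigma\alpha$, and $c\alpha\in\mathfrak p$ for some nonzero form $c\in S_{i-1}$. Let $\beta$ be the largest divisor of $\sigma\alpha$ prime to $\alpha$. By elimination, the ideal $(\alpha,\beta)$ contains a nonzero form $c'\in S_{i-1}$.

Let $g$ be the endomorphism of $\Spec S_i$ defined by $\sigma$. Each component of $\{\alpha=0\}$ dominates $\Spec S_{i-1}$. The ramification index of $g$ along it is therefore $d$ if it is $\{w_i=0\}$, and $1$ otherwise. If $i$ is free, $\{w_i=0\}$ is not a component. If $i$ is not free, $g$ does not map $\{w_i=0\}$ to itself, because $q_i\neq0$. Consequently $\sigma\alpha$ divides $\alpha^d\beta$, and for every $L$
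\begin{equation}\tag{E}\label{mult}
\sigma^L\alpha=H_0H_1,\qquad H_1\text{ prime to }\alpha,\qquad \deg H_0\leq d^{(L+1)/2}\deg\alpha.
\end{equation}
By Lemma~\ref{face}, coprime elements of $S$ remain coprime in $\gr R$, also after applying $\sigma^j$.

Choose $\epsilon$ with $\Delta_n(c\alpha)\geq\epsilon d^n$ on a large set, and a negative power $\gamma$ of $d$ with $\gamma\leq\epsilon/2$. Let $L$ be large and put
\[
\tau=\gamma d^L,\qquad \alpha_j=\sigma^j\wt\alpha,\qquad\beta_j=\sigma^j\wt\beta,\qquad \Gamma=\prod_{0\leq j<L}\beta_j^{\,d^{L-j}}\in R .
\]
Then $\theta(\Gamma)=Ld^L\deg\beta$. The divisibility above gives identities in $R$
\begin{equation}\tag{F}\label{rel}
\alpha_j^d\beta_j=\alpha_{j+1}T_j+U_j,\qquad \theta(U_j)\leq\theta(\alpha_j^d\beta_j)-d^j .
\end{equation}

\smallskip\noindent\emph{Step 2: a filtration in which $\alpha_L$ is smaller.}
Give a new variable $Z$ the degree $\theta(\alpha_L)-\tau\geq d^L/2$. For $P\in R$ let $\theta^*(P)$ be the least degree of a polynomial in $R[Z]$ which gives $P$ at $Z=\alpha_L$. The associated graded ring is
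\[
R^*=(\gr R)[Z]/(H_0H_1).
\]
We claim that for large $m$, and all nonzero $P\in R$,
\begin{equation}\tag{G}\label{claim}
\theta^*(\Gamma^mP)>\theta(\Gamma^mP)-m\tau/2\ \Longrightarrow\ \text{the leading form of $\Gamma^mP$ lies in }H_1R^*.
\end{equation}

Let $\varpi$ be a prime factor of $H_1$ in $\gr R$. Let $\Sigma$ be the set of $G\in R$ whose $\theta$-leading form is not divisible by $\varpi$, and put
\[
\theta_\varpi(P)=\inf_{G\in\Sigma}\bigl(\theta^*(GP)-\theta(G)\bigr),\qquad
\widehat\theta_\varpi(P)=\lim_{m\to\infty}\theta_\varpi(P^m)/m .
\]
Both functions are at most $\theta^*$, ultrametric, and subadditive on products. Multiplication by $G\in\Sigma$ raises each by exactly $\theta(G)$. Put $\delta=\theta-\widehat\theta_\varpi\geq0$. Then $\delta(\alpha_L)\geq\gamma d^L$, and \eqref{rel} gives
\[
\delta(\alpha_l^d\beta_l)\geq\min\bigl(\delta(\alpha_{l+1}),d^l\bigr).
\]
There is $j<L$ such that $\varpi$ divides $\sigma^l\alpha$ exactly when $l>j$. So $\alpha_j\in\Sigma$, and $\beta_l\in\Sigma$ for $l>j$. Descending induction, using $\gamma\leq1/d$, gives $\delta(\alpha_l)\geq\gamma d^l$ for $j<l\leq L$, and then $\delta(\beta_j)\geq\gamma d^j$. Hence $\delta(\Gamma)\geq\tau$, and for large $m$
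\[
\theta_\varpi(\Gamma^mP)\leq\theta(\Gamma^mP)-m\tau/2\qquad\text{for all }P.
\]
Under the hypothesis of \eqref{claim}, the leading form of $\Gamma^mP$ in $R^*$ is therefore killed by a form prime to $\varpi$. So it is divisible by the full power of $\varpi$ in $H_0H_1$. This proves \eqref{claim}.

\smallskip\noindent\emph{Step 3: an auxiliary polynomial.}
Put $M=M_0+1$ and $N=\lfloor m\tau/(2M+2)\rfloor$. We claim that if $L$, and then $m$, are large, there is a nonzero $P\in R$ with
\begin{equation}\tag{H}\label{aux}
\theta(P)\leq N,\qquad\theta^*(\Gamma^mP)\leq m\theta(\Gamma)-MN.
\end{equation}
Suppose not. By \eqref{claim}, the leading forms of the elements of $\Gamma^mR_{\leq N}$ then lie in $H_1R^*\simeq(\gr R)[Z]/(H_0)$. They span a space of dimension $\dim R_{\leq N}\geq c_0N^b$, where $b=\dim R$ and $c_0>0$. Their degrees are at most $CLN$. Here and below the constants do not depend on $L$ or $m$. Counting the powers of $Z$ and using \eqref{mult}, we get for large $m$
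\[
c_0N^b\leq C'\,\frac{LN}{d^L}\,\deg H_0\,(LN)^{b-1}\leq C''L^bd^{-L/2}N^b .
\]
This is false for large $L$.

\smallskip\noindent\emph{Step 4: the contradiction.}
Fix $L,m,P$ as in \eqref{aux}, and then a small $\eta>0$. The form $\prod_{j\leq L}\sigma^j(cc')\in S_{i-1}$ is not in $\mathfrak p$. So there is $n\geq n_*$ at which its contact is less than $\eta d^n$, while $\sigma^nP\neq0$ in $A$ and $\Delta_{n+j}(c\alpha)\geq\epsilon d^{n+j}$ for $0\leq j\leq L$. By \eqref{shift}, $\Delta_{n+j}(cc')<\eta d^n$. Since $cc'\in(c\alpha,\beta)$, it follows that
\[
\Delta_{n+j}(\beta)<\eta d^n\quad(0\leq j\leq L),\qquad \Delta_{n+L}(\alpha)\geq\tau d^n .
\]
The second inequality gives $\nu(\sigma^nQ)\leq d^n\theta^*(Q)$ for all $Q\in R$. The first gives $\nu(\sigma^n\Gamma)\geq d^n(\theta(\Gamma)-2\eta d^L)$. By \eqref{aux},
\[
\nu(\sigma^nP)\leq d^n(-MN+2\eta md^L)<-M_0d^nN\leq-M_0\deg\sigma^nP .
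\]
This contradicts Lemma~\ref{rees}(3).
\end{proof}

\section{Degeneracy of small solutions}

By Lemma~\ref{face}(2), $\sigma$ defines a finite weighted homogeneous endomorphism $g$ of $\Spec S=\af^I$, and so a polarized endomorphism of $X=\operatorname{Proj}S$. Its Green functions are
\[
\mathcal G_v(z)=\lim_n d^{-n}\log\max_i|w_i(g^nz)|_v^{1/\deg w_i}.
\]
The canonical norm of a form $a\in S$ is the function $\langle a\rangle_v=|a|_ve^{-\deg a\cdot\mathcal G_v}$ on $X(\cc_v)$. Its supremum $[a]_v$ is also the supremum of $|a|_v$ on $\mathcal K_v=\{\mathcal G_v\leq0\}$. This set is bounded and totally invariant, and contains a polydisc about $0$. For free $i$ we have $[w_i]_v\leq1$. A \emph{lift} of $a$ is an element of $R$ with leading form $a$.

\begin{lem}\label{lift}
Let $A$ be small, $a\in S$ a nonzero form, $v$ a place and $\eta>0$. For all large $m$, $a^m$ has a lift $P$ with $\|\sigma^nP\|_v\leq(e^\eta[a]_v)^m$ for all $n\geq0$.
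\end{lem}
\begin{proof}
Fix $j$ and put $E=d^{j|I|}$. Division by the characteristic polynomial of $a$ over $\sigma^jS$ gives
\[
a^m=\sum_{l<E}a^l\,\sigma^j(c_{m,l}),
\]
with forms $c_{m,l}$ of degree at most $m\deg a/d^j$. At $z\in\mathcal K_v$, the roots of the characteristic polynomial are the values of $a$ on $g^{-j}(z)\subset\mathcal K_v$. Newton interpolation therefore gives $[c_{m,l}]_v=O(m^E[a]_v^m)$. Take $P=\sum\wt a^{\,l}\sigma^j(\wt c_{m,l})$. Cauchy's inequalities on the polydisc and the bound $\|y_{i,n}\|_v\leq C_v$ give
\[
\|\sigma^nP\|_v\leq m^{O(1)}C^{m\deg a/d^j}[a]_v^m,
\]
with $C$ independent of $j$. Choose $j$ large.
\end{proof}

Fix a complex place $v_0$ and let $\mu$ be the canonical measure on $X(\cc)$. The next lemma says that $\mu$ has no mean value property with respect to a hypersurface. It plays the role that Lopes's theorem on harmonic measure \cite{Lo} has in one variable.

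\begin{lem}\label{mean}
Let $b_0\in S$ be a nonzero form. There are a monomial $e$ in the free $w_i$ and a form $b\in b_0S$ of the same degree, both divisible by all free $w_i$, such that $\int\log\langle e+b\rangle_{v_0}d\mu<0$.
\end{lem}
\begin{proof}
For free $i$, the integrable function $\log\langle w_i\rangle_{v_0}\leq0$ is multiplied by $d$ under $g$. As $\mu$ is invariant, it vanishes on the support of $\mu$. Let $S'$ be obtained from $S$ by inverting the free $w_i$. For $x\in S'$ let $\lambda(x)$ be the $\mu$-integral of its part of degree zero. Let $T:S'\to S'$ be the normalized trace, which averages over the fibres of $g$. Then $\lambda\circ T=\lambda$ and $T(x\,\sigma y)=T(x)y$. So the proper ideal
\[
\mathfrak k=\{x:\lambda(xS')=0\}
\]
is stable under $T$. Its zero set $Y$ is nonempty, and $g^{-1}(Y)\subset Y$. Indeed, if $g(z)\in Y$ and $z\notin Y$, some $x\in\mathfrak k\otimes\overline K$ vanishes on the whole fibre through $z$ except at $z$, and then $Tx(g(z))\neq0$.

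Suppose that $\mathfrak k\neq0$. Take the least $i$ for which the projection of $Y$ to the first $i$ coordinates is not dense. The closure of that projection has a finite number $c\geq1$ of points over a general $z\in\af^{i-1}$. They include all preimages, under $w^d+q_i(z)$, of the $c$ points over $g(z)$. If $i$ is free, these points are nonzero and $c\geq dc$, which is absurd. Otherwise $c\geq d(c-1)+1$. So $c=1$, the point over $z$ is $0$, and the point over $g(z)$ is $q_i(z)$. This forces $q_i=0$, contrary to Lemma~\ref{face}(2).

Thus $\mathfrak k=0$, and $\lambda(b'/e)\neq0$ for some $b'\in b_0S$ and some $e$, both of the required kind. For small $\epsilon\in K$,
\[
\int\log\langle e+\epsilon b'\rangle_{v_0}d\mu=\int\log|1+\epsilon b'/e|\,d\mu=\operatorname{Re}\bigl(\epsilon\lambda(b'/e)\bigr)+O(|\epsilon|^2).
\]
As $K$ is dense in $\cc$, this is negative for some $\epsilon$.
\end{proof}

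\begin{prop}\label{return}
If $A$ is small and every $A_{\mathfrak q}$ is degenerate, then $A$ is degenerate.
\end{prop}
\begin{proof}
Suppose that $A$ is not degenerate. Since $\gr A$ is reduced, there is a nonzero form $b_0\in S$ with $\pi_n(b_0)=0$ for all large $n$. Take $e$ and $b$ from Lemma~\ref{mean}, of degree $D$. Apply Theorem~\ref{yuan} to a continuous $\psi\geq\log\langle e+b\rangle_{v_0}$ with negative integral. We get $M\geq1$ and a nonzero form $a$ with
\[
[e^Ma]_v\leq1\quad(v\neq v_0),\qquad[(e+b)^Ma]_{v_0}<1.
\]
Outside a finite set of places we have $C_v=1$ and $a$ has integral coefficients. There put $P_v=(\wt e^{\,M}\wt a)^m$. At the remaining places use Lemma~\ref{lift}. For one large $m$ we obtain lifts $P_v$ of $(e^Ma)^m$ for $v\neq v_0$, and a lift $P_{v_0}$ of $((e+b)^Ma)^m$, such that
\begin{equation}\tag{I}\label{prod}
\prod_v\|\sigma^nP_v\|_v^{n_v}<1\qquad\text{for all }n.
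\end{equation}
We will find $n$ for which all $\sigma^nP_v$ have the same nonzero leading form in $\gr A$. Then \eqref{prod} contradicts Proposition~\ref{fekete}.

Let $E=m(MD+\deg a)$ and put
\[
x_n=\sigma^n(\wt e^{\,M}\wt a)^m,\qquad x_n'=\sigma^n\bigl((\wt e+\wt b)^M\wt a\bigr)^m .
\]
By Proposition~\ref{contact}, we can let $n\to\infty$ with $\Delta_n(a)=o(d^n)$. By (B1),
\[
\deg x_n\geq\nu(x_n)=d^nE-o(d^n).
\]
Changing a lift alters its image under $\sigma^n$ by an element of degree at most $d^n(E-1)$. So it remains to show that $\nu_j(x_n'-x_n)<\deg x_n$ for each $\nu_j$ of Lemma~\ref{rees}.

Suppose first that $\nu_j(y_{i,n})=d^n\theta_i$ for all free $i$ and all large $n$. Then $\nu_j(\sigma^n\wt e)=d^nD>\nu_j(\sigma^n\wt b)$, because $\pi_n(b)=0$. Hence $\nu_j(x_n'-x_n)<\nu_j(x_n)\leq\deg x_n$.

Otherwise $t_n=d^n\theta_i-\nu_j(y_{i,n})$ is positive for some free $i$ and some $n\geq n_*$. The equation of chain $i$ gives $t_{n+1}\geq\min(dt_n,d^n)$, so $t_n\geq cd^n$ from then on, with $c>0$. As $w_i$ divides $e$ and $b$, both $\nu_j(x_n)$ and $\nu_j(x_n')$ are at most $d^n(E-c)<\deg x_n$.
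\end{proof}

Let $\Theta(A)$ be the space of rational weights $\chi$, of any sign, for which the equations of the system and the ideal of $A$ are homogeneous. Call $A$ \emph{conical} if all $m_i=0$, each $Q_i$ involves only chains $j<i$, and $\Theta(A)$ contains a positive weight. The solutions $A_{\mathfrak q}$ are conical.

\begin{prop}\label{conical}
A small conical solution $A$ with $r=\dim A<|I|$ is degenerate.
\end{prop}
\begin{proof}
We use descending induction on $\rho=\dim\Theta(A)\leq|I|$. Suppose that $A$ is not degenerate, and write $w_i=y_{i,0}$. If $Q_i=0$, then $w_i\neq0$ in $A$. A weight in $\Theta(A)$ is determined by its values at such indices. Choose a set $I_0$ of $\rho$ of them with $\Theta(A)\simeq\qq^{I_0}$. Distinct monomials in the $w_j$, $j\in I_0$, have distinct multidegrees. So these $w_j$ are algebraically independent, and $\rho\leq r$. Let $K_0$ be the field they generate.

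\smallskip\noindent\emph{Case 1: $\rho=r$.} Take $i\notin I_0$. There are $q\geq1$ and a Laurent monomial $e$ in the $w_j$, $j\in I_0$, such that $w_i^q/e$ has multidegree zero. Each $\sigma^n(w_i^q/e)$ satisfies an equation over $K_0$ of degree at most $[\Frac A:K_0]$. Clearing denominators and taking a homogeneous component gives such an equation over $K$. So $\sigma^n$ has a nonzero kernel on a fixed finite-dimensional space of polynomials, and Lemma~\ref{north} gives a contradiction.

\smallskip\noindent\emph{Case 2: $\rho<r$.} The generic fibre of $\Spec A\to\af^{I_0}$ is affine of positive dimension. So there is an integer-valued divisorial degree function $\nu_0$ which is trivial on $K_0$ and positive on some $w_i$. Take the least such $i$. Then $\nu_0(y_{i,n})=d^n\nu_0(w_i)$, since $\nu_0\leq0$ on the earlier chains.

Let $\chi\in\Theta(A)$ be positive and integral, and write $x=\sum x_l$ for the decomposition by $\chi$-degree. For a large integer $M$, put
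\[
\nu(x)=\max_l\bigl(\nu_0(x_l)+Ml\bigr).
\]
This is a degree function, $\nu\geq\nu_0$ on $A$, and $\nu(w_j)>0$ whenever $Q_j=0$. Let $\theta$ be its weight from Lemma~\ref{weights}. If $Q_j=0$, then $\theta_j=\nu(w_j)$. The other $\theta_j$ are positive by \eqref{adm}. Condition (B3) holds with $n_0=0$: use $y_{j,n}^d=y_{j,n+1}-\sigma^nQ_j$, with induction on $j$ and descending induction on $n$. So $(\nu,\theta)$ is a branch.

The weight $\theta-M\chi$ vanishes on $I_0$ and is positive at $i$, so $\theta\notin\Theta(A)$. The filtration of Lemma~\ref{rees} respects the gradings in $\Theta(A)$, and minimal primes are homogeneous. Hence $\Theta(A_{\mathfrak q})\supset\Theta(A)+\qq\theta$. By Corollary~\ref{inherit} and induction, every $A_{\mathfrak q}$ is degenerate. Proposition~\ref{return} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~C]
By Corollary~\ref{inherit} and Proposition~\ref{conical}, every $A_{\mathfrak q}$ is degenerate. Apply Proposition~\ref{return}.
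\end{proof}

\section{Application to regular polynomial automorphisms}

We treat the maps of Theorems~A and~B together, enlarging $K$ when necessary. For a shift-like map, a scalar conjugation makes $p$ monic. For a H\'enon map, put $u=s$ and $k=2s$, write $f^n(x_{-1},x_0)=(x_{n-1},x_n)$, and let $x_n=(z_{ns},\dots,z_{ns+s-1})$. In both cases we get polynomials $z_m$ on $\af^k$, for $m\in\zz$, satisfying
\begin{equation}\tag{J}\label{rec}
z_{m+s}=z_m^d+(\text{terms of degree}<d\text{ in }z_{m-u+1},\dots,z_{m+s-1})+a_mz_{m-u},
\end{equation}
with $a_m\neq0$.

For $n\geq1$ the polynomials $z_{ns},\dots,z_{ns+s-1}$ have degree $d^n$. By induction, their leading forms involve only $z_0,\dots,z_{s-1}$ and have no nontrivial common zero in these variables. The same holds backwards, with blocks of length $u$. So the indeterminacy loci of $f$ and $f^{-1}$ are cut out at infinity by $z_0=\dots=z_{s-1}=0$ and by $z_{-u}=\dots=z_{-1}=0$, and $f$ is regular. In the shift-like case $d_+=d^u$, $d_-=d^s$ and $\Lambda(\varphi)=d$.

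The equations \eqref{rec} give two monic systems with state ring $K[\af^k]$. The \emph{forward} system has variables $z_{i+ns}$ with $0\leq i<s$. The \emph{backward} system has variables $\lambda_iz_{-1-i-nu}$ with $0\leq i<u$, where $\lambda_i^{d-1}=-1/a_{-1-i}$. Their shifts are the pullbacks by maps $F^+$ and $F^-$, and (S1) holds for weights $\kappa^\pm$, as follows:
\[
\begin{array}{lllll}
\text{shift-like:}&F^+=\varphi^s,&F^-=\varphi^{-u},&\kappa^+(z_m)=d^{m/s},&\kappa^-(z_m)=d^{-m/u};\\
\text{H\'enon:}&F^+=f,&F^-=f^{-1},&\kappa^+(z_m)=d^{\lfloor m/s\rfloor},&\kappa^-(z_m)=d^{-\lfloor m/s\rfloor}.
\end{array}
\]
In either system a nonzero admissible weight is positive. This follows from \eqref{adm} and either $\gcd(s,u)=1$ or the second condition for being well coupled. We extend weights to all $z_m$ by letting $n$ run over $\zz$.

\begin{lem}\label{max}
Let $\theta^\pm$ be admissible for the two systems and put $\omega_m=\max(\theta^+(z_m),\theta^-(z_m))$. Let $\nu$ be a degree function on a quotient of $K[\af^k]$. If $\nu(z_m)\leq\omega_m$ for all but finitely many $m$, then this holds for all $m$.
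\end{lem}
\begin{proof}
Every monomial in \eqref{rec} other than $z_m^d$ has degree less than $d$ and $\omega$-weight at most $d\omega_m$. For pure powers this is admissibility, and for the others it follows from (S2). Suppose that $t=\max_m(\nu(z_m)-\omega_m)$ is positive and is attained at $m$. Then $\nu(z_m^d)=d\omega_m+dt$, while $\nu\leq d\omega_m+(d-1)t$ on all other terms. This is impossible.
\end{proof}

On $(\af^k)^N$ we use the sums of the Green functions and of the heights of the factors. Let $F=(F^+\times F^-)^{\times N}$ act on $(\af^k\times\af^k)^N$.

\begin{prop}\label{orbit}
Let $V\subsetneq(\af^k)^N$ be irreducible with dense small points. Suppose that its projection to any $j$ factors has dimension at least $j$. Then the diagonal copy of $V$ in $(\af^k\times\af^k)^N$ lies in a proper irreducible $F$-periodic subvariety.
\end{prop}
\begin{proof}
Through the diagonal, $A=K[V]$ is a solution of the disjoint union of $N$ forward and $N$ backward systems. Here $|I|=Nk>\dim A$.

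\smallskip\noindent\emph{$A$ is small.} Put
\[
\|x\|_v=\inf_{\epsilon>0}\ \sup\{|x(z)|_v:z\in V(\cc_v),\ G_v(z)\leq\epsilon\}.
\]
Applying $\varphi^{\pm1}$, or $f^{\pm1}$ in the H\'enon case, multiplies $G_v$ by at most $d$. So \eqref{green} gives $\|z_m\|_v\leq e^{c_v}$ for all $m$. Let $x\neq0$ and $\eta>0$, and let $T$ be a sufficiently large finite set of places. By \eqref{green} there is $C$ such that, on $V(\cc_v)$,
\[
\log|x|_v\leq\log(\|x\|_v+\eta)+CG_v\quad(v\in T),\qquad\log|x|_v\leq CG_v\quad(v\notin T).
\]
Apply the product formula at points where $x\neq0$ and $\hh\to0$. This gives $\sum_{v\in T}n_v\log(\|x\|_v+\eta)\geq0$. Let $\eta\to0$ and enlarge $T$.

\smallskip\noindent\emph{$A$ has a branch.} By Rado's theorem on independent transversals \cite{Ra}, we can choose one coordinate from each factor so that these $N$ functions are algebraically independent on $V$. Complete them to a transcendence basis and extend the total degree to $\Frac A$. After scaling, this gives an integer-valued divisorial $\nu$ with a pole in each factor. Let $\theta$ be its weight from Lemma~\ref{weights}.

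Suppose that $\theta$ vanishes on the forward system of some factor. Lemma~\ref{max} then applies there with $\theta^+=\epsilon\kappa^+$ and $\theta^-=C\kappa^-$, for a fixed $C$ and every $\epsilon>0$. Thus $\nu(z_m)\leq C\kappa^-(z_m)$, and so $\nu(z_m)\leq0$ for large $m$. Since any $k$ consecutive $z_m$ generate $K[\af^k]$, there is no pole in that factor, a contradiction. The backward case is symmetric, so $\theta>0$. Lemma~\ref{max} gives (B3), because $\omega_m=\theta^\pm(z_m)$ when $\pm m$ is large.

By Theorem~C, the closure $Z$ of $\bigcup_{n\geq n'}F^n(V)$ is proper for some $n'$. As $F(Z)\subset Z$ and $F$ is an automorphism, $F(Z)=Z$. Take a component of $Z$ containing $V$.
\end{proof}

\begin{lem}\label{simple}
A shift-like map with $\gcd(s,u)=1$ has no periodic subvariety $W$ with $0<\dim W<k$.
\end{lem}
\begin{proof}
Let $f^q(W)=W$ and $r=\dim W$, and work at an archimedean place. By \eqref{green}, the measures $(dd^cG^+)^i\wedge(dd^cG^-)^{r-i}\wedge[W]$ have finite mass, and one of them is nonzero. Pullback by $f^q$ preserves its mass and multiplies it by $d^{q(ui-s(r-i))}$. So $ki=sr$, and $k$ divides $r$.
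\end{proof}

\begin{proof}[Proof of Theorem~A]
We begin with (2), using Cartesian powers in the manner of \cite{CHM}. If (2) fails, there are sets $\Sigma_j$ of $j$ points with $\hh<1/j$, each lying on a hypersurface of degree at most $D$. Call an irreducible $V\subset(\af^k)^N$ \emph{thick} if $\limsup_j|V\cap\Sigma_j^N|/j^N>0$. For $N=\binom{k+D}{k}$, the determinant of the monomials of degree at most $D$ vanishes on every $\Sigma_j^N$. So a proper thick subvariety exists. Choose one with $N$ minimal, and then with $V$ minimal.

Then $V$ has positive dimension and dense small points, and it dominates every product of $N-1$ factors. So Proposition~\ref{orbit} applies and gives $Z$. Choose a minimal set $J$ of the $2N$ factors such that the closure $Z_J$ of the projection of $Z$ is proper in $(\af^k)^J$. For each $l\in J$, the map $Z_J\to(\af^k)^{J\setminus\{l\}}$ is dominant. Its fibre over a general periodic point is a proper periodic closed subset of $\af^k$, which is finite by Lemma~\ref{simple}. So all these maps are generically finite, and the value of $\Lambda$ for $F$ on $(\af^k)^{J\setminus\{l\}}$ does not depend on $l$. But $\Lambda(F^+)=d^s\neq d^u=\Lambda(F^-)$. Hence the factors in $J$ are all forward or all backward, and they correspond to distinct factors of $(\af^k)^N$.

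It follows that one of the projections $V\to(\af^k)^{N-1}$ has finite fibres of bounded size over a dense open set. By the minimality of $N$, the complement of that set contains $o(j^{N-1})$ points of $\Sigma_j^{N-1}$. So $|V\cap\Sigma_j^N|=o(j^N)$, a contradiction.

By (2), every sequence of distinct periodic points is generic. So (3) follows from \cite[Theorem~A]{Le}.

For (1) we specialize, as in \cite{DF}. Suppose that a hypersurface contains infinitely many periodic points. Choose a finitely generated $\qq$-algebra $\mathcal O\subset\overline K$ over which $\varphi^{\pm1}$ and an equation of the hypersurface are defined, with $p$ monic and one coefficient of the equation equal to $1$. The scheme $\Fix(\varphi^n)$ is defined by \eqref{rec} with $m\in\zz/n\zz$, so it is finite and free over $\mathcal O$. A homomorphism from the integral closure of $\mathcal O$ in $\overline K$ to $\overline\qq$ therefore specializes periodic points to periodic points. The number of fixed points of $\varphi^n$ specializing to a given point is at most its multiplicity. By Shub and Sullivan \cite{SS}, this multiplicity is bounded independently of $n$. So the specialized hypersurface contains infinitely many periodic points, contrary to (2).
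\end{proof}

\begin{proof}[Proof of Theorem~B]
Part (1) is Proposition~\ref{orbit} with $N=1$. Now assume the hypothesis of (2), and suppose that $V$ has dense small points. We first construct $\iota$, following \cite[\S2]{GZ}.

Let $Z$ be the irreducible periodic subvariety given by (1), of period $q$. Both of its projections are dominant. They are generically finite, because their fibres over general periodic points are proper and periodic. The largest open set over which a projection is finite and \'etale is invariant under $f^q$. So it has finite complement and is simply connected. Hence $Z$ is the closure of the graph of a birational map $\iota$ such that $\iota^{\pm1}$ are regular outside finite sets. Thus $\iota$ is a polynomial automorphism. It fixes $V$ pointwise and satisfies $\iota f^q=f^{-q}\iota$. The set $\Fix(\iota^2)$ is periodic and contains $V$, so $\iota^2=1$.

Now let $\iota$ be any such involution, and let $W\subset\Fix(\iota)$ be irreducible of positive dimension. Consider $K[W]$ as a solution of the forward system alone. A divisorial degree function with a pole has positive forward weight $\theta$, as in Proposition~\ref{orbit}. On $W$ we have $f^{-qn}=\iota f^{qn}$. So, for $c\in\{0,1\}$, a degree function bounded by $c\,\theta(z_m)$ for $m\gg0$ is bounded by $c\,C\kappa^-(z_m)$ for $m\ll0$, where $C$ does not depend on the degree function. Lemma~\ref{max} gives (B3), so $K[W]$ has a branch.

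By Lemma~\ref{rees}(2), $\dim W\leq s$. If equality holds, then $x_n:W\to\af^s$ is dominant for large $n$; here all offsets $n_i$ are zero. If $\dim V<s$, then Theorem~C for the forward system puts $V$ in a proper periodic subvariety, which is excluded. So $V$ is an $s$-dimensional component of $\Fix(\iota)$.

Conversely, let $V$ be such a component. For large $n$, the points $z\in V$ at which all coordinates of $x_n$ are roots of unity are Zariski dense. At these points the Weil height satisfies $h(f^{n+1}z)\leq h(f^nz)+C$, with $C$ independent of $n$ and $z$. By \eqref{green},
\[
d^{n+1}\hh^+(z)\leq d^n\hh^+(z)+d^{-n}\hh^-(z)+C'.
\]
On $V$ we also have $\hh^-\leq(\deg\iota)\,\hh^+$. Hence $\hh(z)=O(d^{-n})$, and $V$ has dense small points.
\end{proof}

\end{document}
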